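# The minimizing Sard conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete, smooth, equiregular sub-Riemannian structure and a point $o$ such that every length minimizer from $o$ to a certain compact set of positive measure is strictly abnormal. This disproves the minimizing Sard conjecture. In the example the cut locus has positive measure, the distance from $o$ is not differentiable almost everywhere, and uniqueness in the Brenier–McCann theorem fails.

## 1. Introduction

A sub-Riemannian structure is a smooth bracket-generating distribution of constant rank with a smooth metric on it. It is *equiregular* if, for each $i$, the brackets of length at most $i$ span a space of constant dimension. A horizontal curve from $o$ is *abnormal* if it is a critical point of the endpoint map. It is *normal* if, parametrized with constant speed, it is the projection of a trajectory of the geodesic Hamiltonian. It is *strictly abnormal* if it is abnormal and not normal.

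The comparison theorems of Barilari and Rizzi [4] apply along ample normal geodesics. To deduce their Bonnet–Myers theorem, it is enough that such minimizers reach a dense set. To compare volumes in the same way, one needs them to reach almost every point. This leads to the following conjecture of Rifford and Trélat [14, Conjecture 1], also posed by Agrachev [2, Problem III].

**Minimizing Sard conjecture.** *On a complete sub-Riemannian manifold, the endpoints of the abnormal minimizers issuing from a given point form a set of measure zero.*

The best previous results are these.

- Building on [14], Agrachev [1] proved that this set is nowhere dense.
- Chitour, Jean and Trélat [6] proved that generic structures of rank at least three have no nontrivial abnormal minimizers.
- Rifford [13] proved the conjecture in corank two and for generic distributions of rank at least two.
- Lerario, Rizzi and Tiberio [9] disproved the Sard conjecture for arbitrary, not necessarily minimizing, abnormal curves. Their example satisfies the minimizing conjecture.
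- Wang and Zelenko [17] gave an equiregular counterexample to the same non-minimizing conjecture. They do not address minimizers.

The minimizing conjecture is the version that governs the distance function. It appears as a hypothesis in work on synthetic curvature bounds, for instance in [5]. We show that it is false.

**Theorem.** *On some Euclidean space there are a complete, equiregular, $C^\infty$ sub-Riemannian structure with distance $\mathsf d$, a point $o$, and a compact set $\mathcal A$ of positive Lebesgue measure such that:*

1. *every length minimizer from $o$ to a point of $\mathcal A$ is strictly abnormal;*
2. *$\mathsf d(o,\cdot)$ is not differentiable at any point of $\mathcal A$;*
3. *there are distinct points $o_1,o_2$ with $\mathsf d(o_1,\cdot)=\mathsf d(o_2,\cdot)$ on $\mathcal A$.*

By (1) and (2), normal minimizers from $o$ miss a set of positive measure. The cut locus of $o$, that is, the complement of the set of smooth points, has positive measure.

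By (3), every coupling of the normalized Lebesgue measure on $\mathcal A$ with $\frac12(\delta_{o_1}+\delta_{o_2})$ is optimal for the cost $\mathsf d^2$. So optimal plans from an absolutely continuous measure need not be unique, and need not be induced by maps. The sub-Riemannian Brenier–McCann theorem [7] therefore does not extend to all complete structures.

The dimension of the example is very large. The real-analytic case, including Carnot groups, is not settled here.

### Idea of the proof

Our curves choose a digit at each of infinitely many stages, so that their endpoints fill a set of positive measure. This is Kupka's mechanism [8], brought into sub-Riemannian geometry in [9]. The difficulty is to make the curves minimize length.

A competitor can straighten a curve slightly. This displaces the endpoint by some amount $\zeta$ and saves a length much larger than $|\zeta|$. The competitor can then try to undo the displacement by choosing other digits. To defeat this, the length, as a function of the endpoint, must decrease with infinite slope in the direction of the displacement, at every point of a set of positive measure.

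For a smooth field of directions this is impossible, since a function of one variable has an infinite right derivative only on a null set. Sections 2 and 3 show that it is possible for a rough field of directions. That construction is inspired by Nikodym sets and by Katok's singular foliation [11]. Sections 4 and 5 build the rough field into a smooth control system. Section 6 lifts the system to an equiregular structure.

Standard facts, such as Chow's theorem and the ball–box estimates, can be found in [3].

## 2. A lemma on needles

Let $\mathbb H=\mathbb R\times\mathbb R^k\times\mathbb R^k$ be the Heisenberg group, with product and automorphisms
$$(h,y,w)(h',y',w')=(h+h',\,y+y'+h'w,\,w+w'),\qquad \delta_r(h,y,w)=(rh,r^3y,r^2w).$$
We view $q=(h,y,w)$ as a needle with *tip* $p(q)=(h,y)$ and points $p_\tau(q)=(h+\tau,y+\tau w)$, $\tau\ge0$. We call $h$ the height. We use sup norms for needles and tips, and put
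$$Q_n=[0,1]^{1+k}\times[-1/n,1/n]^k.$$

**Lemma 1.** *There are integers $R,k\ge2$ and a constant $C$ with the following property. For all large $n$, with $\ell=R^{-n}/n$, there are a finite set $\mathcal C_n\subset\mathbb H$ and a function $\operatorname{rk}:\mathcal C_n\to\mathbb Z\cap[0,\frac14\ell^{-1/16}]$ such that:*

*(a) $c\,\delta_\ell Q_n\subset Q_n$ for $c\in\mathcal C_n$, and $\#\mathcal C_n\ge(1-C/n)\ell^{-1-3k}$.*

*(b) Let $c\ne c'$ be in $\mathcal C_n$, $q\in c\,\delta_\ell Q_n$, $q'\in c'\delta_\ell Q_n$ and $\tau\ge0$. If $|p_\tau(q')-p(q)|<\ell^3/n$, then $\operatorname{rk}(c')>\operatorname{rk}(c)$.*

Taking $\tau=0$ in (b) and exchanging $c,c'$ shows that the sets $p(c\,\delta_\ell Q_n)$ are disjoint. Each has volume $\ell^{1+3k}$, so $\#\mathcal C_n\le\ell^{-1-3k}$.

*Proof.* The integer $R\ge4$ is fixed in Step 4. Put $k=R^2$ and $m=\lceil\sqrt n\rceil$, with $n$ large in terms of $R$. In this proof $C_0,C_1,C_2$ and the constants in $O(\cdot)$ are absolute. Sums over $j$ run over $m<j\le n$. An *interval of level $j$* is an interval $[iR^{-j},(i+1)R^{-j})\subset[0,1)$ with $i\in\mathbb Z$.

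**Step 1: foliations by segments.** We define functions $w_j:[0,1)\times\mathbb R\to\mathbb R$, smooth in the second variable $y$, with $|\partial_yw_j|\le R^j$. Start with $w_m=0$. For an interval $I=[a,a+R^{-j})$ of level $j$, put
$$v_I(\xi)=w_{j-1}(a,\xi)+\frac{R^{-j}}{8\pi}\sin(2\pi R^{2j}\xi).$$
Then $|v_I'|\le R^j/2$. Hence the segments $y=\xi+(h-a)v_I(\xi)$, $h\in I$, foliate $I\times\mathbb R$. Let $\xi_j(h,y)$ be the label $\xi$ of the segment through $(h,y)$, and put $w_j=v_I\circ\xi_j$ on $I\times\mathbb R$. We have $\frac23\le\partial_y\xi_j\le2$, so $|\partial_yw_j|\le R^j$.

Over $I$, the segments of levels $j-1$ and $j$ through $(a,\xi)$ are at most $R^{-2j}/8\pi$ apart, and $w_{j-1}$ is constant on the former. Therefore $|w_j-w_{j-1}|\le R^{-j}/4\pi$, and
$$|w_n-w_j|\le R^{-j-1}/6\qquad(m\le j\le n).\tag{1}$$
For $y\in\mathbb R^k$ we apply $w_j$ and $\xi_j$ to each coordinate.

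**Step 2: the labels predict the digits of $h$.** Write $\{\cdot\}$ for the fractional part, and set
$$\Theta_j(h,y)=\frac8k\sum_{i=1}^k\cos\big(2\pi R^{2j}\xi_j(h,y_i)\big).$$
We claim that for each $h$, and all $y\in[0,1)^k$ outside a set of measure $O(R^4/n)$,
$$\sum_j\big(\Theta_j(h,y)-\{R^jh\}\big)^2\le C_0nR^{-2}.\tag{2}$$

Fix $h$. For scalar $y$ put $e_j(y)=8\cos(2\pi R^{2j}\xi_j(h,y))-\{R^jh\}$. In the variable $\xi=\xi_j(h,y)$,
$$dy=\Big(1+\tfrac14\{R^jh\}\cos(2\pi R^{2j}\xi)+O(1/R)\Big)d\xi .$$
So $\int e_j\,dy=O(R^{-2j-1})$ over each full period in $\xi$. It follows that $e_j$ has average $O(1/R)$ on every interval of length $R^{1-2j}$. Also $e_j$ is $32\pi R^{2j}$-Lipschitz, so it oscillates by $O(1/R)$ on intervals of length $R^{-1-2j}$.

Let $\mathbb E_j$ be the conditional expectation for the partition of $[0,1)$ into intervals of length $R^{1-2j}$. The functions $f_j=\mathbb E_{j+1}e_j-\mathbb E_je_j$ are pairwise orthogonal, with $|f_j|\le18$ and $f_j=e_j+O(1/R)$. Now
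$$\sum_j\Big(\frac1k\sum_if_j(y_i)\Big)^2=\frac1{k^2}\sum_{i,i'}\sum_jf_j(y_i)f_j(y_{i'}).$$
The terms with $i=i'$ contribute at most $18^2n/k=18^2nR^{-2}$. For $i\neq i'$, the inner sum has squared $L^2$ norm $\sum_{j,j'}(\int f_jf_{j'})^2\le18^4n$. By Chebyshev's inequality, the terms with $i\ne i'$ contribute at most $nR^{-2}$ outside a set of measure $18^4R^4/n$. This proves the claim.

If $y$ is moved by at most $2\ell^3$, each $\Theta_j$ changes by at most $1/R$. So (2) persists with a larger absolute constant $C_1$. Call $(h,y)$ *good* if it satisfies (2) with $C_1$ in place of $C_0$.

**Step 3: the set $\mathcal C_n$.** Let $\mathcal C_n$ consist of the points $c=(h_c,y_c,w_c)$, where $w_c=w_n(h_c,y_c)$ and $(h_c,y_c)$ is a good point of
$$(1+8/n)(\ell\mathbb Z\times\ell^3\mathbb Z^k)\cap[2\ell,1-2\ell]^{1+k}.$$
Step 2 gives the count in (a). The inclusion in (a) holds because $|w_c|\le R^{-m-1}\le1/(2n)$, by (1).

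Write $c'\to c$ if $T:=h_c-h_{c'}>0$ and
$$|y_c-y_{c'}-Tw_{c'}|\le\ell|w_c-w_{c'}|+6\ell^2T.\tag{3}$$
We show that the hypothesis of (b) implies $c'\to c$. Comparing heights gives $0\le\tau\le T+\ell+\ell^3/n$, so $T\ge0$ by the spacing of the grid. Let $h\in[h_c,h_c+\ell]$ be the height of $q$. Comparing $y$-coordinates gives
$$|y_c-y_{c'}-Tw_{c'}+(h-h_c)(w_c-w_{c'})|\le(1+2/n)\ell^3+\tau\ell^2/n.\tag{4}$$
Suppose $T=0$. The right side of (4) is then at most $(1+4/n)\ell^3$. Since $\ell|\partial_yw_n|\le1/n$, the left side is at least $(1-1/n)(1+8/n)\ell^3$. This is a contradiction. So $T\ge\ell$ and $\tau\le3T$, and (4) gives (3).

Define $\operatorname{rk}(c)$ as the largest number of arrows in a chain $c\to c_1\to c_2\to\cdots$. Then (b) holds. It remains to bound the length of a chain.

**Step 4: chains are short.** Fix a chain. Suppose consecutive members $c'\to c$ have their heights in one interval $I$ of level $j$, where $m<j\le n$. Put $\Xi=|\xi_j(p(c))-\xi_j(p(c'))|$. By (1), $|w_c-w_{c'}|\le R^j\Xi/2+R^{-j-1}/3$. Compare $p(c)$ with the point at the same height on the level $j$ segment through $p(c')$. By (1) and (3),
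$$\Xi\le2\Big(TR^{-j-1}/6+\ell\big(R^j\Xi/2+R^{-j-1}/3\big)+6\ell^2T\Big).$$
Since $\ell R^j\le1/n$ and $\ell\le T$, this gives $\Xi\le4TR^{-j-1}$. Summing, $\xi_j$ varies by at most $4R^{-2j-1}$ on the part of the chain over $I$. So $R\Theta_j$ varies there by at most $64\pi$. For each such $I$ containing a height of the chain, let $a_I$ be one of these values of $R\Theta_j$.

Let $I_{n+1}\subset I_n\subset\dots\subset I_{m+1}$ be the intervals containing the height $h$ of a member of the chain. The position of $I_{j+1}$ in $I_j$ is $\nu_j=\lfloor R\{R^jh\}\rfloor$. Since the tip of this member is good,
$$\sum_j(\nu_j-a_{I_j})^2\le C_2n.$$
On the other hand, $\sum_{\nu\in\mathbb Z}e^{-(\nu-a)^2}\le3$ for every real $a$. Summing successively over $\nu_n,\nu_{n-1},\dots$ gives
$$\sum_{I_{n+1}}\exp\Big(-\sum_j(\nu_j-a_{I_j})^2\Big)\le R^{m+1}3^n,$$
where $I_{n+1}$ runs over the intervals of level $n+1$ that contain a height of the chain. So there are at most $R^{m+1}(3e^{C_2})^n$ of them. Each contains at most $n$ heights of the chain.

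Fix $R\ge(3e^{C_2})^{32}$. The chain then has at most $nR^{m+1+n/32}\le\frac14\ell^{-1/16}$ members, for large $n$. ∎

## 3. Digit systems

A *digit system* in a simply connected nilpotent Lie group is a sequence of nonempty finite subsets $D_j$, defined for all large $j$, such that for some $c,C>0$
$$\#D_j\le e^{Cj^2},\qquad|\log a|\le e^{-cj^3}\quad(a\in D_j).$$
We use only the digits of index $j\ge J$. For a string $\omega=(a_j)\in\prod_{j\ge J}D_j$, put $[\omega]=a_Ja_{J+1}\cdots$.

From now on $J$ is large, **the constants $c,C>0$ and those in $O(\cdot)$ do not depend on $J$**, and $o(1)$ refers to $J\to\infty$.

### 3.1. A weight that drops steeply along a field of 3-planes

Let $k$ be as in Lemma 1, and set
$$K=\mathbb H\times\mathbb R^3\times\mathbb R^{k\times3},\qquad E_0=\mathbb R^{k\times3}\times\mathbb R\times\mathbb R^k,\qquad E_1=\mathbb R^3\times E_0,\qquad\mathcal S=\operatorname{Hom}(\mathbb R^3,E_0).$$
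Here $K$ is a direct product of groups, and $\mathbb R^3$ has its Euclidean norm. For $\mathbf q=(h,y,w,Z,Y)\in K$ define $z(\mathbf q)\in E_1$ and $S(\mathbf q)\in\mathcal S$ by
$$z(\mathbf q)=(Z,\ Y,\ h-|Z|^2,\ y-YZ),\qquad S(\mathbf q)\zeta=\big(w\zeta^{\mathsf T},\ -2Z\cdot\zeta,\ -Y\zeta-(Z\cdot\zeta)w\big).$$

**Proposition 2.** *There are a digit system in $K$ and weights $\phi_j:D_j\to[0,e^{-cj^3}]$ such that, with $\phi(\omega)=\sum_{j\ge J}\phi_j(a_j)$:*

*(a) The compact set of all $z([\omega])$ has positive measure in $E_1$.*

*(b) Let $\mathbf q=[\omega]$, $\mathbf q'=[\omega']$, $|\zeta|\le1$ and $\delta=|z(\mathbf q')+(\zeta,S(\mathbf q')\zeta)-z(\mathbf q)|$. Then*
$$\phi(\omega')-\phi(\omega)+C\delta^{1/128}\ \ge\ c\,\big(|\zeta|+|\mathbf q-\mathbf q'|\big)^{1/4}.$$

*Proof.* Put $\ell_j=j^{-2}R^{-j^2}$ and $r_j=\ell_1\cdots\ell_j$. For large $j$ we have $r_{j-1}^2\le r_j$. Let $D_j$ consist of the elements
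$$(\delta_{r_{j-1}}c,\ r_j\nu),\qquad c\in\mathcal C_{j^2},\quad\nu\in\{0,\dots,\ell_j^{-1}-1\}^{3+3k},$$
with weight $\phi_j=r_j^{1/16}\operatorname{rk}(c)\le\frac14r_{j-1}^{1/16}$. This is a digit system, and
$$\sum_{i\ge j}\max\phi_i\le\tfrac12r_{j-1}^{1/16}.\tag{5}$$
Let $q$ be the $\mathbb H$-component of $[\omega]$. By Lemma 1(a), for each $j\ge J$,
$$q\in q_{<j}\,\delta_{r_{j-1}}\big(c_j\delta_{\ell_j}Q_{j^2}\big),\qquad q_{<j}=\prod_{J\le i<j}\delta_{r_{i-1}}c_i.\tag{6}$$

(a) The images under $p$ of the sets in (6) are nested compact cells of volume $r_j^{1+3k}$, with diameters tending to zero. Cells of the same generation are disjoint. So the tips $p(q)$ fill a set of measure at least $r_{J-1}^{1+3k}\prod_{j\ge J}(1-C/j^2)>0$. Independently, $(Z,Y)$ fills a cube. Finally, $z$ is a diffeomorphism in the variables $(h,y,Z,Y)$.

(b) We first prove that, for $0\le\tau\le1$ and $\delta_0=|p_\tau(q')-p(q)|$,
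$$\phi(\omega')-\phi(\omega)+2\delta_0^{1/128}\ge c\,(\tau+|q-q'|)^{1/8}.\tag{7}$$
If $c_j=c_j'$ for all $j$, then $q=q'$, the weights agree and $\delta_0\ge\tau$, so (7) holds. Otherwise let $j$ be the first index with $c_j\ne c_j'$. By (6), $|q-q'|\le2r_{j-1}$ and $\tau\le r_{j-1}+\delta_0$.

Suppose $\delta_0\ge r_j^4$. Then $r_{j-1}\le\delta_0^{1/8}$, and (5) gives $|\phi(\omega')-\phi(\omega)|\le\delta_0^{1/128}$. Since $\delta_0$ is bounded, (7) follows.

Suppose $\delta_0<r_j^4$. The map $q_{<j}\delta_{r_{j-1}}(\cdot)$ acts on tips and needles by an affine map whose inverse is $2r_{j-1}^{-3}$-Lipschitz. As $2r_{j-1}^{-3}r_j^4\le\ell_j^3/j^2$, Lemma 1(b) gives $\operatorname{rk}(c_j')>\operatorname{rk}(c_j)$. By (5),
$$\phi(\omega')-\phi(\omega)\ge\tfrac12r_j^{1/16}\ge\tfrac12r_{j-1}^{1/8}.$$
Since $\tau+|q-q'|\le4r_{j-1}$, (7) follows again.

Now define $\pi:E_1\to\mathbb R^{1+k}$ by $\pi(Z,Y,h_1,y_1)=(h_1+|Z|^2,\ y_1+YZ)$. Expanding gives
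$$\pi\big(z(\mathbf q)+(\zeta,S(\mathbf q)\zeta)\big)=(h+|\zeta|^2,\ y+|\zeta|^2w)=p_{|\zeta|^2}(q).$$
So for $\tau=|\zeta|^2$ we have $\delta_0\le C\delta$. Also $|Z-Z'|+|Y-Y'|\le C(\delta+|\zeta|)$. These bounds and (7) give (b). ∎

### 3.2. Flat sections of Carnot groups

Fix $N=1536$. For a Euclidean space $E$, let $G(E)$ be the Carnot group of step $N$ with Lie algebra
$$\mathbb RX\oplus E^{(1)}\oplus\dots\oplus E^{(N)}.$$
Each $E^{(i)}$ is a copy of $E$, the operator $\operatorname{ad}X$ maps $E^{(i)}$ identically onto $E^{(i+1)}$ for $i<N$, and all other brackets vanish. The first layer is $\mathbb RX\oplus E^{(1)}$. In Carnot groups, $\mathsf d$ denotes the left-invariant Carnot distance, and Euclidean estimates refer to exponential coordinates.

We identify $E$ with the central subgroup $\exp E^{(N)}$. Let $\operatorname{top}(g)\in E$ be the last component of $\log g$. For $z\in E$ we have
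$$\operatorname{top}(gz)=\operatorname{top}(g)+z,\qquad|\operatorname{top}(g)|\le C\mathsf d(1,g)^N,\qquad c|g-g'|\le\mathsf d(g,g')\le C|g-g'|^{1/N},\tag{8}$$
the last on bounded sets. Each $L\in GL(E)$ induces an automorphism of $G(E)$, which fixes $X$ and acts by $L$ on each $E^{(i)}$. We also call it $L$. It is $\max(1,\|L\|)$-Lipschitz.

The next construction is a variant, with gaps, of Strichartz's tilings [16].

**Proposition 3.** *There is a digit system in $G(E)$ such that:*

*(a) If $B\subset E$ is compact and has positive measure, then $\{[\omega]z:\omega\text{ a string},\ z\in B\}$ has positive measure.*

*(b) If $z,z'\in E$ and $\epsilon=\mathsf d([\omega]z,[\omega']z')\le1$, then $|z-z'|\le C\epsilon^{N/2}$.*

*Proof.* Let $\bar G=G(E)/E$. In this proof $\delta_r$ denotes the Carnot dilations. The lattice $\bigoplus_{i<N}\frac1{(i-1)!}\mathbb Z^{\dim E}$ is invariant under $e^{\pm\operatorname{ad}X}$. Together with $\exp X$ it generates a lattice $\Gamma\subset\bar G$. This has a fundamental domain $\Omega\ni1$ that is a half-open box in the coordinates $\exp(v)\exp(\xi X)$.

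Put $n_j=2^{j^2}$ and $\varepsilon_j=(n_1\cdots n_j)^{-1}$. Let $\Gamma_j$ be the set of $a\in\delta_{1/n_j}\Gamma$ for which the cell $a\,\delta_{1/n_j}\Omega$ is at distance at least $1/n_j$ from $\bar G\setminus\Omega$. These cells are disjoint. They cover $\Omega$ except for points within Carnot distance $C/n_j$ of $\partial\Omega$. Those points are within Euclidean distance $O(1/n_j)$ of $\partial\Omega$, so they have measure $O(1/n_j)$.

Lift each $a\in\Gamma_j$ to $\hat a\in G(E)$ with $\operatorname{top}(\hat a)=0$. The sets $D_j=\{\delta_{\varepsilon_{j-1}}\hat a:a\in\Gamma_j\}$ form a digit system.

The image of $[\omega]$ in $\bar G$ is the common point of the nested cells $\bar a_J\cdots\bar a_j\,\delta_{\varepsilon_j}\Omega$. Since $\sum1/n_j<\infty$, these images fill a set of positive measure. Fubini's theorem gives (a).

Suppose $\omega,\omega'$ first differ at index $j$. Their images lie in different cells of generation $j$, and each is at distance at least $\varepsilon_{j+1}$ from the complement of its cell. So $\epsilon\ge\varepsilon_{j+1}\ge\varepsilon_{j-1}^2$, and
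$$\mathsf d([\omega],[\omega'])\le C\varepsilon_{j-1}\le C\sqrt\epsilon.$$
The bound $C\sqrt\epsilon$ is trivial if $\omega=\omega'$. As $z'$ is central, $\mathsf d(z,z')\le\epsilon+\mathsf d([\omega],[\omega'])\le C\sqrt\epsilon$. Now (8) gives (b). ∎

## 4. A smooth control system

Regard $K$ also as a vector space through its coordinates, and put
$$E_2=K\times\mathcal S,\qquad G_1=G(E_1),\qquad G_2=G(E_2),\qquad M_0=\mathbb R\times\mathbb R^2\times G_1\times G_2.$$
Points of $M_0$ are written $(t,x,g_1,g_2)$, and $o_0=(0,0,1,1)$. We use the following notation.

- $D^1_j\subset K$ is the digit system of Proposition 2. The systems $D^2_j\subset G_1$ and $D^3_j\subset G_2$ are those of Proposition 3.
- $\mathbf r(g_2)\in K$ is the first component of $\operatorname{top}(g_2)$.
- $\iota(\zeta)=(\zeta,0)\in E_1$ for $\zeta\in\mathbb R^3$.
- For $S\in\mathcal S$, $L_S$ is the shear $(Z,z_0)\mapsto(Z,z_0+SZ)$ of $E_1$, and also the induced automorphism of $G_1$. Thus $L_SL_{S'}=L_{S+S'}$.

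### Stages

The *digit stages* are the intervals $I^i_j=i+[2^{-j},2^{1-j}]$, for $i=1,2,3$ and $j\ge J$. We also fix disjoint closed intervals $I^0_0<\dots<I^0_{\nu_0}$ in $(0,\frac12)$, the *free stages*. The number $\nu_0$ is specified in Section 6 and depends only on $k$ and $N$.

For each stage $I$, rescale two fixed smooth nonnegative bump functions to obtain $\psi_I$ and $\chi_I$. The function $\psi_I$ is supported inside $I$ and equals $1$ on its middle half. The function $\chi_I$ is supported inside the middle third of $I$ and has integral $1$. Put
$$\rho=\Big(\sum_{i=1}^3\sum_{j\ge J}e^{-j^2}\psi_{I^i_j}+J^{-1}\sum_{\nu=0}^{\nu_0}\psi_{I^0_\nu}\Big)^3,\qquad\rho_j=e^{-3j^2},\qquad b_j=e^{-j^{5/2}}.$$
The function in parentheses is smooth, with $C^2$ norm $o(1)$. Therefore
$$\|\rho\|_{C^2}=o(1),\qquad|\rho''|\le o(1)\,\rho^{1/3}.\tag{9}$$

During a digit stage, the argument of $x$ selects a digit. Fix smooth functions $\upsilon,\alpha:\mathbb R\to[0,1]$. The function $\upsilon$ is supported in $(\frac12,2)$ and equals $1$ on $[\frac34,\frac54]$. The function $\alpha$ is supported in $(-\frac12,\frac12)$ and equals $1$ on $[-\frac3{10},\frac3{10}]$.

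For $I=I^i_j$, label the $n=\#D^i_j$ digits by $\mathbb Z/n\mathbb Z$, and put $\theta=n\arg(x)/2\pi$. Let $\langle\theta\rangle$ be the distance from $\theta$ to the nearest integer, and let $a(\theta)$ be the digit labelled by that integer. For $t\in I$ put
$$\begin{aligned}
\mathsf a^i(t,x)&=\chi_I(t)\,\upsilon(|x|/\rho_j)\,\alpha(\langle\theta\rangle)\,\log a(\theta),\\
\Phi(t,x)&=\chi_I(t)\,\upsilon(|x|/\rho_j)\,\alpha(\langle\theta\rangle)\,\phi_j(a(\theta))\qquad(\text{only for }i=1),\\
B(t,x)&=\chi_I(t)\,\upsilon(|x|/\rho_j)\,\big(1-\alpha(5\langle\theta\rangle)\big)\,b_j,
\end{aligned}$$
and extend these functions by zero. On a stage of index $j$, their derivatives of order $l$ are at most $C_le^{C(l+1)j^2}b_j$. This is summable in $j$, so the functions are smooth on $\mathbb R\times\mathbb R^2$.

### The system

Fix a smooth $\chi_*\ge0$ supported in $(\frac32,\frac74)$, with integral $1$. Fix smooth monotone functions $m_0,\dots,m_3:\mathbb R\to[0,1]$ as follows:

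- $m_0$ falls from $1$ to $0$ on $[4,5]$, and $m_1$ falls from $1$ to $0$ on $[7,8]$;
- $m_2$ rises from $0$ to $1$ on $[6,7]$, and $m_3$ rises from $0$ to $1$ on $[9,10]$.

Put $P(t,x)=m_0(t)\big(|x|^2-\rho(t)^2\big)$.

The control is $U=(u_0,u,u',f,v_1,v_2)$, with its Euclidean norm. Here $u_0\in\mathbb R$, $u,u'\in\mathbb R^2$, $f=(f_K,f_{\mathcal S})\in E_2$, and $v_i$ lies in the first layer of $G_i$. We write $v=(v_1,v_2)$. Superscripts $\mathrm L,\mathrm R$ denote left- and right-invariant vector fields, and elements of $E_i$ are read as central vector fields on $G_i$. With $\mathbf r=\mathbf r(g_2)$, the system is
$$\begin{aligned}
\dot t&=u_0,\qquad\dot x=m_1u+m_2u',\\
\dot g_1&=u_0\Big[\chi_*L_{-S(\mathbf r)}z(\mathbf r)+\big(L_{-S(\mathbf r)}\mathsf a^2\big)^{\mathrm R}\Big]+\iota(P^2u_0,\,m_1u)+m_3\,\partial_\epsilon\big|_{\epsilon=0}L_{\epsilon f_{\mathcal S}}g_1+v_1^{\mathrm L},\\
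\dot g_2&=u_0\Big[\big((\mathsf a^1)^{\mathrm R}(\mathbf r),\ \chi_*S(\mathbf r)\big)+(\mathsf a^3)^{\mathrm R}\Big]-m_3f+v_2^{\mathrm L}.
\end{aligned}\tag{10}$$
The *cost* of a control is $\int(1+\Phi+B)|U|\,ds$. Let $\mathsf d_0$ be the infimum of the cost between two points.

Write (10) as $\dot\gamma=\sum_{i=0}^rU_iX_i$, with $U_0=u_0$. The smooth fields $X_i$ are not everywhere independent. However, their brackets of length at most $N$ span $TM_0$ everywhere. Indeed the fields $v_i^{\mathrm L}$ generate $TG_i$, we have $m_1+m_2>0$, and $X_0t=1$. In particular $\mathsf d_0$ is continuous.

### Model curves

For $T\in[11,12]$ and $b\in\mathbb R^2\times E_2$, let $\Lambda_1(T,b)$ be the minimum of $\int|(u_0,u',f)|\,ds$ subject to
$$\dot t=u_0,\qquad t\text{ runs from }6\text{ to }T,\qquad\int(m_2u',m_3f)\,ds=b.$$
The minimum exists by weak compactness. Truncating $t$, we may take a minimizer with $6\le t\le T$. We have $\Lambda_1(T,0)=T-6$. Appending a segment at $t=T$ shows that $\Lambda_1$ is $1$-Lipschitz in $b$.

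A *model curve* starts at $o_0$ and depends on the following data:

- angles $\theta_0,\dots,\theta_{\nu_0}$ for the free stages;
- strings $\omega^1,\omega^2,\omega^3$ for the three digit systems;
- $T\in[11,12]$, and $x_*\in\mathbb R^2$, $(\mathbf q_*,S_*)\in E_2$ of norm at most $1/J$.

Write $\mathbf q=[\omega^1]$. The curve has two parts.

In the first part, $t$ increases from $0$ to $6$ and only $u_0,u$ are used. We take $|x|=\rho(t)$, with $\arg x$ constant on each stage. On a free stage $\arg x$ is the chosen angle. On a digit stage, $\theta$ is the integer labelling the chosen digit. Thus $P=B=0$.

Stage $I^i_j$ multiplies on the left by its digit, sheared by $L_{-S(\mathbf q)}$ when $i=2$, and these stages occur in order of decreasing $j$. So the stages $I^1_j$ bring $\mathbf r$ to $\mathbf q$, and at $t=6$ we have
$$x=0,\qquad g_1=L_{-S(\mathbf q)}\big([\omega^2]z(\mathbf q)\big),\qquad g_2=[\omega^3]\,(\mathbf q,S(\mathbf q)).$$

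In the second part, $u=0$, $v=0$, and we use a minimizer for $\Lambda_1(T,b)$, where
$$b=\big(x_*,\ (\mathbf q,S(\mathbf q))-(\mathbf q_*,S_*)\big).$$
The endpoint is
$$\Big(T,\ x_*,\ L_{-S_*}\big([\omega^2]z(\mathbf q)\big),\ [\omega^3](\mathbf q_*,S_*)\Big),\tag{11}$$
and the cost is
$$\Lambda_0+\phi(\omega^1)+\Lambda_1(T,b)=T+o(1),\qquad\Lambda_0=\int_0^6\sqrt{1+\rho'^2}\,dt.\tag{12}$$

Let $\mathcal A_0$ be the compact set of all the endpoints (11). By Proposition 3(a), the last coordinate ranges over a set of positive measure. When it is fixed, Propositions 2(a) and 3(a) show that the third coordinate still ranges over a set of positive measure. So **$\mathcal A_0$ has positive measure.**

## 5. Model curves are optimal

**Proposition 4.** *For large $J$, every model curve minimizes the cost between its endpoints. Along every cost minimizer from $o_0$ to a point of $\mathcal A_0$, we have $v=0$ and $\partial_x\mathsf a^3=0$.*

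*Proof.* Take a control with endpoint (11) and cost at most (12). Parametrize it on $[0,\Lambda]$ with $|U|=1$. Then
$$\int(1-u_0)\,ds+\int B\,ds=o(1).$$
So the total backward motion of $t$ is $o(1)$, and all controls other than $u_0$ have $L^1$ norm $o(1)$. In particular $x=o(1)$.

Let $s_1$ be the first time at which $t=6$. Afterwards $t>5$. Put
$$\zeta=(\zeta_0,\zeta_1,\zeta_2)=\int_0^\Lambda(P^2u_0,\ m_1u)\,ds=o(1).$$

**Step 1: the gain from straightening.** This is a variant of the estimate for Montgomery's abnormal minimizer; compare [10]. On $[0,s_1]$ we have $\dot x=u$. Put
$$\varrho=|x|,\qquad\vartheta=\arctan\rho'(t),\qquad\mathsf e=1-u_0\cos\vartheta-\dot\varrho\sin\vartheta\ge0,$$
$$\mathcal E=\int_0^{s_1}\mathsf e\,ds=o(1),\qquad\Pi=\Big(\int_0^{s_1}P^2ds\Big)^{1/3}.$$
We have $\cos\vartheta\,dt+\sin\vartheta\,d\varrho=\sqrt{1+\rho'^2}\,dt+\sin\vartheta\,d(\varrho-\rho)$. Integrating by parts gives
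$$s_1\ge\Lambda_0+\mathcal E-\int_0^{s_1}|\varrho-\rho|\,|\rho''|\,ds.$$
Now $|\varrho-\rho|\rho^{1/3}\le|\varrho^2-\rho^2|^{2/3}$, and $m_0=1$ where $\rho\neq0$. By (9) and Hölder's inequality, the last integral is at most $o(1)\Pi$.

Since $P(0)=0$ and $|\dot P|\le1$, we have $\max|P|^3\le3\Pi^3$, so $\max|P|\le2\Pi$. Where $u_0<\frac12$ we have $\mathsf e\ge\frac13$. Hence $1\le2u_0+9\mathsf e$ everywhere. Multiplying by $P^2$ and integrating gives $\Pi^3\le2|\zeta_0|+36\Pi^2\mathcal E$. Therefore
$$\max|P|\le2\Pi\le C(\mathcal E+|\zeta|^{1/3}),\qquad s_1\ge\Lambda_0+\tfrac12\mathcal E-|\zeta|^{1/3}.\tag{13}$$

The total backward motion of $t$ on $[0,s_1]$ is at most $3\mathcal E$. Also $1-u_0^2-\dot\varrho^2\le2\mathsf e$, so
$$\int_0^{s_1}\Big(|v|+|x|\,\big|\tfrac d{ds}\arg x\big|\Big)ds\le C\sqrt{\mathcal E},\tag{14}$$
where the second term is read as zero when $x=0$.

Define
$$\Delta=\mathcal E+|\zeta|^{1/3}+\int_0^\Lambda B\,ds,\qquad\epsilon=\int_{s_1}^\Lambda|v|\,ds,\qquad\mathcal R=\Delta+\int_0^\Lambda|v|\,ds.$$
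Then $\mathcal R=o(1)$, and (14) gives $\mathcal R^2\le C(\Delta+\epsilon^2)$. We shall prove that $\mathcal R=0$.

**Step 2: the competitor selects digits.** Let $j_1\ge J$ be the first index with $b_{j_1}\le\Delta$. If $\Delta=0$, put $j_1=\infty$.

Consider a stage $I=I^i_j$ with $j<j_1$, so that $\Delta<b_j$. Let $s'$ and $s''$ be the first and last times at which $t$ lies in the closed middle third of $I$. On $[s',s'']$ the following hold, for large $J$.

- The coordinate $t$ stays in the middle half of $I$, because $3\mathcal E<|I|/12$.
- We have $|x|/\rho_j\in(\frac34,\frac54)$, by (13).
- The angle $\theta$ varies by at most $e^{Cj^2}\sqrt{b_j}<\frac1{10}$, by (14).

Moreover $\int_{s'}^{s''}\chi_I\,ds\ge\int_{s'}^{s''}\chi_Iu_0\,ds=1$. If $\langle\theta\rangle\ge\frac1{10}$ throughout, then $\int B\,ds\ge b_j>\Delta$, which is false. So $\theta$ stays within $\frac15$ of one integer. Let $a$ be the digit with that label. On $[s',s'']$ we then have
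$$\mathsf a^i=\chi_I\log a,\qquad\partial_x\mathsf a^i=0,\qquad\Phi=\chi_I\phi_j(a)\ \text{ if }i=1.\tag{15}$$

These digits define strings $\omega'^1,\omega'^2,\omega'^3$, which we complete arbitrarily for $j\ge j_1$. If $j_1<\infty$, the digits of index $j\ge j_1$, their weights, and the functions $\mathsf a^i$ on their stages all have total size at most
$$\sum_{j\ge j_1}C2^je^{-cj^3}\le b_{j_1}^N\le\Delta^N.$$
In particular,
$$\int\Phi\,ds\ge\phi(\omega'^1)-\Delta^N.\tag{16}$$
After reaching the middle third of $I^i_j$ with $j<j_1$, the curve never returns to a stage to its left. So by (15), the solution of $\dot\kappa^i=u_0(\mathsf a^i)^{\mathrm R}(\kappa^i)$ starting at the identity has final value
$$\kappa^i=[\omega'^i]+O(\Delta^N).\tag{17}$$

**Step 3: the endpoint.** Put $\mathbf q'=[\omega'^1]$, $S'=S(\mathbf q')$ and $\tilde z=z(\mathbf q')+(\zeta,S'\zeta)$. Let $s_2$ be the first time at which $t=9$. Afterwards $t>8$.

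Let $\gamma_i$ solve $\dot\gamma_i=v_i^{\mathrm L}$ with $\gamma_i(0)=1$, so $\mathsf d(1,\gamma_i)\le\mathcal R$. On $[0,s_2]$ write $g_i=\hat g_i\gamma_i$. The other terms of (10) are right-invariant there, for given values of $t,x,\mathbf r$. So $\hat g_i$ solves (10) with the term $v_i^{\mathrm L}$ removed and with the same function $\mathbf r(s)$.

Until $t$ first reaches $3$, the point $\hat g_2$ lies in $E_2$. Let $\hat{\mathbf q}$ be its $K$-component. By (8), $\mathbf r=\hat{\mathbf q}+O(\mathcal R^N)$. Since $\dot{\hat{\mathbf q}}=u_0(\mathsf a^1)^{\mathrm R}(\mathbf r)$, and right-invariant fields on $K$ are affine in our coordinates, Gronwall's inequality gives $\hat{\mathbf q}=\kappa^1+O(\mathcal R^N)$.

The terms $\mathsf a^1,\chi_*,\mathsf a^2,\mathsf a^3$ act one after another, because $t$ moves backward by only $o(1)$. By (17), $\mathbf r=\mathbf q'+O(\mathcal R^N)$ whenever $\chi_*$ or $\mathsf a^2$ is nonzero. Using Gronwall's inequality and (17) again, we obtain
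$$\begin{aligned}
\hat g_1(s_2)&=L_{-S'}\big([\omega'^2]z(\mathbf q')\big)\,\iota(\zeta)+O(\mathcal R^N)=L_{-S'}\big([\omega'^2]\tilde z\big)+O(\mathcal R^N),\\
\hat g_2(s_2)&=[\omega'^3](\mathbf q',S')+O(\mathcal R^N).
\end{aligned}$$
By (8), these errors are $O(\mathcal R)$ in the Carnot distance.

After $s_2$, only the terms containing $f$ and $v$ act on $g_1,g_2$. Put $\beta=(\beta_K,\beta_{\mathcal S})=\int m_3f\,ds=o(1)$. The $f$ terms apply the shear $L_{\beta_{\mathcal S}}$ to $g_1$ and the central translation $-\beta$ to $g_2$. The shears involved are uniformly Lipschitz, so the $v$ terms contribute a further Carnot distance $O(\mathcal R)$. Comparing with (11),
$$\mathsf d\Big(L_{-S_*}\big([\omega^2]z(\mathbf q)\big),\ L_{\beta_{\mathcal S}-S'}\big([\omega'^2]\tilde z\big)\Big)\le C\mathcal R,\tag{18}$$
$$\mathsf d\Big([\omega^3](\mathbf q_*,S_*),\ [\omega'^3]\big((\mathbf q',S')-\beta\big)\Big)\le C\mathcal R.\tag{19}$$

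By (19) and Proposition 3(b),
$$|(\mathbf q',S')-\beta-(\mathbf q_*,S_*)|\le C\mathcal R^{N/2}.\tag{20}$$
So in (18) we may replace $L_{\beta_{\mathcal S}-S'}$ by $L_{-S_*}$, at the price of a Carnot distance $C\mathcal R^{1/2}$. Applying $L_{S_*}$ and then Proposition 3(b) gives $|\tilde z-z(\mathbf q)|\le C\mathcal R^{N/4}$.

Put $\sigma=|\zeta|+|\mathbf q-\mathbf q'|=o(1)$. Since $N/512=3$, Proposition 2(b) yields
$$\phi(\omega'^1)-\phi(\omega^1)\ge c\,\sigma^{1/4}-C\mathcal R^3.\tag{21}$$

**Step 4: comparing costs.** We have
$$b':=\int_{s_1}^\Lambda(m_2u',m_3f)\,ds=\big(x_*-(\zeta_1,\zeta_2),\ \beta\big).$$
By (20), $|b'-b|\le C\sigma+C\mathcal R^3$. Minkowski's inequality gives
$$\Lambda-s_1\ge\sqrt{\Lambda_1(T,b')^2+\epsilon^2}\ge\Lambda_1(T,b)+c\epsilon^2-C\sigma-C\mathcal R^3.\tag{22}$$

The competitor costs $s_1+(\Lambda-s_1)+\int\Phi\,ds+\int B\,ds$. By (13), (16), (21) and (22), this exceeds the model cost (12) by at least
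$$\tfrac12\mathcal E+\int B\,ds+c\epsilon^2+\big(c\sigma^{1/4}-C\sigma-|\zeta|^{1/3}\big)-C\mathcal R^3.$$
Since $|\zeta|\le\sigma=o(1)$, the term in parentheses is at least $|\zeta|^{1/3}$. So the excess is at least
$$\tfrac12\Delta+c\epsilon^2-C\mathcal R^3\ \ge\ c\mathcal R^2-C\mathcal R^3.$$
The excess is nonpositive by assumption, and $\mathcal R=o(1)$. For large $J$ this forces $\mathcal R=0$, and the two costs are equal. Then $v=0$ and $j_1=\infty$, and (15) gives $\partial_x\mathsf a^3=0$ along the curve. ∎

## 6. Proof of the Theorem

Fix $J$ as in Proposition 4. We add variables, in the spirit of Rothschild and Stein [15], and use the free stages to fill them.

### An equiregular lift

Put $(\mu_1,\mu_2,\mu_3)=(1,\cos t,\sin t)/\sqrt2$, so that $\sum\mu_a^2=1$. Let $\mathcal V$ be the real linear span of the fields $\mu_aX_i$. Since $X_0t=1$ and $X_it=0$ for $i\ge1$,
$$\begin{aligned}
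[\mu_aX_0,\mu_bX_0]&=(\mu_a\mu_b'-\mu_b\mu_a')X_0,\\
[\mu_aX_0,\mu_bX_i]-[\mu_bX_0,\mu_aX_i]&=(\mu_a\mu_b'-\mu_b\mu_a')X_i\qquad(i\ge1).
\end{aligned}$$
These Wronskians span $\{1,\cos t,\sin t\}$, so $\mathcal V\subset[\mathcal V,\mathcal V]$. By induction, the real span of the brackets of length exactly $l$ of elements of $\mathcal V$ increases with $l$. Since $X_i\in\mathcal V$, the brackets of length exactly $N$ span $TM_0$ at every point.

Let $F$ be the free nilpotent Lie group of step $N-1$ on $3(r+1)$ generators, with left-invariant generating fields $Y_{ia}$. We take $\nu_0=\dim F$. As promised, this depends only on $k$ and $N$. The manifold $M=M_0\times F$ is diffeomorphic to a Euclidean space. Put $o=(o_0,1)$.

Consider the fields $\mu_aX_i+Y_{ia}$ on $M$. For $l<N$, their brackets of length at most $l$ span a space of the largest possible dimension, namely that of the free nilpotent Lie algebra of step $l$. This is seen by projecting to $F$. Their brackets of length $N$ have zero $F$-component and span $TM_0$. So these fields are a frame of an equiregular bracket-generating distribution. All the ranks are maximal, so this remains true after a sufficiently small smooth perturbation supported in a fixed compact set.

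Let $A_1,\dots,A_{\nu_0}$ be a basis of the Lie algebra of $F$. Writing $x=(x_1,x_2)$, put
$$W=J^3x_2\sum_{\nu=1}^{\nu_0}\chi_{I^0_\nu}(t)A_\nu^{\mathrm R},$$
$$\hat X_{0a}=\mu_a(X_0+\varepsilon\eta W)+Y_{0a},\qquad\hat X_{ia}=\mu_aX_i+Y_{ia}\quad(i\ge1),$$
where $\eta$ is a cutoff function. A control $U$ for (10) lifts to the control $\hat U_{ia}=\mu_aU_i$, which has the same norm. Conversely, a control $\hat U$ projects to $U_i=\sum_a\mu_a\hat U_{ia}$, with $|U|\le|\hat U|$.

With $\eta\equiv1$ and $|\varepsilon|\le1$, all lifts from $o$ of model curves stay in one compact set $\mathcal K$. Choose $\eta\in C_c^\infty(M)$ equal to $1$ on $\mathcal K$. For small $\varepsilon$, the fields $\hat X_{ia}$ frame an equiregular bracket-generating distribution.

Give this distribution the metric in which $\sum\hat U_{ia}\hat X_{ia}$ has norm $\Psi\,(1+\Phi+B)|\hat U|$. Here $\Psi\ge1$ is smooth, equals $1$ on $\mathcal K$, and grows fast enough to make the structure complete. Such a $\Psi$ exists because the metric extends to a Riemannian one, and every Riemannian metric has a complete conformal multiple [12].

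The length of a horizontal curve is at least the cost of its projection under $\operatorname{pr}:M\to M_0$. Equality holds for lifted model curves. By Proposition 4, **lifted model curves are length minimizers.**

### Filling the fibres

At $t=1$, a lifted model curve lies over $(1,0,1,1)\in M_0$. Its $F$-coordinate is
$$\Sigma_\varepsilon(\theta_0,\dots,\theta_{\nu_0})=\exp(\varepsilon\sin\theta_{\nu_0}A_{\nu_0})\cdots\exp(\varepsilon\sin\theta_1A_1)\,\Sigma_0(\theta_0,\dots,\theta_{\nu_0}),$$
where $\Sigma_0$ is smooth and independent of $\varepsilon$. In the frame $A_\nu^{\mathrm R}$, the Jacobian matrix in $(\theta_1,\dots,\theta_{\nu_0})$ at the origin is $\varepsilon\,\mathrm{Id}$ plus a fixed matrix. Fix a small $\varepsilon$ for which it is invertible.

By the inverse function theorem, there is a nonempty open set $O\subset F$ contained in the image of $\Sigma_\varepsilon(\theta_0,\cdot)$ for every $\theta_0$ near $0$. Choose two distinct such values of $\theta_0$. Let $o_1,o_2$ be the points of the corresponding lifted curves above the midpoint of $I^0_0$. They have different $x$-coordinates, and they are reached after the same length.

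For $t\ge1$, the $F$-coordinate is multiplied on the right by an element that does not depend on the free angles. So for each $a\in\mathcal A_0$, the fibre $\{a\}\times F$ contains a right translate of $O$ in which every point is the endpoint of two lifted model curves, one through $o_1$ and one through $o_2$. Both are minimizers. These points therefore belong to the closed set
$$\mathcal A'=\big\{m\in\operatorname{pr}^{-1}\mathcal A_0:\ \mathsf d(o,m)=\mathsf d_0(o_0,\operatorname{pr}m),\ \ \mathsf d(o_1,m)=\mathsf d(o_2,m)\big\}.$$
By Fubini's theorem, $\mathcal A'$ has positive measure.

### All minimizers to $\mathcal A'$ are abnormal

Let $\gamma$ be a minimizer from $o$ to a point of $\mathcal A'$. Its projection minimizes the cost, so $v=0$ and $\partial_x\mathsf a^3=0$ along it, by Proposition 4.

Let $\varpi\neq0$ be a left-invariant one-form on $G_2$ that annihilates the first and last layers. Put
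$$H(t,x,g_2)=\varpi\big((\mathsf a^3)^{\mathrm R}\big),\qquad\lambda=\varpi-H\,dt.$$
By (10), the nowhere vanishing form $\lambda$ on $M$ annihilates the distribution.

Right-invariant fields preserve $\varpi$. By Cartan's formula, the contraction of $d\varpi$ with $(\mathsf a^3)^{\mathrm R}$ is $-d_{G_2}H$, and its contraction with any vector in $E_2$ is zero. The $G_2$-component of $\dot\gamma$ is $u_0(\mathsf a^3)^{\mathrm R}$ plus a vector in $E_2$. Hence
$$i_{\dot\gamma}d\varpi=-u_0\,d_{G_2}H,\qquad d_{G_2}H(\dot\gamma)=0.$$
Since $\partial_xH=0$ along $\gamma$, we also have $i_{\dot\gamma}(dH\wedge dt)=-u_0\,d_{G_2}H$. Thus $i_{\dot\gamma}d\lambda=0$.

Let $\xi$ be the variation field of a family of horizontal curves from $o$ through $\gamma$. Differentiating the identity $\lambda(\dot\gamma)=0$ along the family gives
$$\frac d{ds}\lambda(\xi)=d\lambda(\dot\gamma,\xi)=0.$$
So $\lambda$ annihilates the image of the differential of the endpoint map, and $\gamma$ is abnormal.

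### Conclusion

The exponential map at $o$ factors through the endpoint map. So the endpoint of a curve that is both normal and abnormal is a critical value of the exponential map. By the classical Sard theorem, these values form a null set. Let $\mathcal A\subset\mathcal A'$ be a compact set of positive measure that avoids them. Then (1) and (3) of the Theorem hold.

Finally, suppose $\mathsf d(o,\cdot)$ is differentiable at $m\in\mathcal A$. Let $\operatorname{End}$ be the endpoint map on $L^2$ controls over $[0,1]$, relative to an orthonormal frame. The function
$$U\longmapsto\tfrac12\|U\|_{L^2}^2-\tfrac12\mathsf d(o,\operatorname{End}U)^2$$
is nonnegative. It vanishes at the control of a constant-speed minimizer to $m$, and it is differentiable there. So its differential vanishes there, which is the Lagrange multiplier rule for a normal geodesic. This contradicts (1) and proves (2). ∎

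## References

1. A. Agrachev, *Any sub-Riemannian metric has points of smoothness*, Dokl. Math. 79 (2009).
2. A. Agrachev, *Some open problems*, in Geometric Control Theory and Sub-Riemannian Geometry, Springer INdAM Ser. 5 (2014), 1–13.
3. A. Agrachev, D. Barilari, U. Boscain, *A Comprehensive Introduction to Sub-Riemannian Geometry*, Cambridge Univ. Press, 2020.
4. D. Barilari, L. Rizzi, *Comparison theorems for conjugate points in sub-Riemannian geometry*, ESAIM Control Optim. Calc. Var. 22 (2016).
5. S. Borza, L. Rizzi, *Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures*, arXiv:2505.09681.
6. Y. Chitour, F. Jean, E. Trélat, *Genericity results for singular curves*, J. Differential Geom. 73 (2006).
7. A. Figalli, L. Rifford, *Mass transportation on sub-Riemannian manifolds*, Geom. Funct. Anal. 20 (2010).
8. I. Kupka, *Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds*, Proc. Amer. Math. Soc. 16 (1965).
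9. A. Lerario, L. Rizzi, D. Tiberio, *A sub-Riemannian endpoint map with no regular values*, arXiv:2609.05991.
10. W. Liu, H. Sussmann, *Shortest paths for sub-Riemannian metrics on rank-two distributions*, Mem. Amer. Math. Soc. 118 (1995).
11. J. Milnor, *Fubini foiled: Katok's paradoxical example in measure theory*, Math. Intelligencer 19 (1997).
12. K. Nomizu, H. Ozeki, *The existence of complete Riemannian metrics*, Proc. Amer. Math. Soc. 12 (1961).
13. L. Rifford, *Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry*, J. Éc. polytech. Math. 10 (2023), 1195–1244.
14. L. Rifford, E. Trélat, *Morse–Sard type results in sub-Riemannian geometry*, Math. Ann. 332 (2005).
15. L. Rothschild, E. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976).
16. R. Strichartz, *Self-similarity on nilpotent Lie groups*, Contemp. Math. 140 (1992).
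17. B. Wang, I. Zelenko, *An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps*, arXiv:2610.24080.
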